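\documentclass[11pt]{llncs}
\usepackage{amsmath,amssymb}
\usepackage{cite}
\usepackage{times}

\newcommand{\msf}{\mathop{\rm msf}\nolimits}
\let\oldendproof\endproof
\def\endproof{\qed\oldendproof}

\begin{document}

\title{Faster Dynamic Tree-Cotree Decompositions\\ and Minimum Spanning Forests}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle
\pagestyle{plain}

\begin{abstract}
We give a deterministic data structure that maintains the minimum spanning tree, the maximum spanning cotree, and the resulting generators of the fundamental group, for a weighted graph embedded on a surface of genus $g$, in amortized time $O(\log n+\log^3 g)$ per update. Edges may be inserted, deleted, contracted, expanded, or reweighted, and the genus may change. This improves Eppstein's bound of $O(\log n+\log^4 g)$. The improvement also holds without an embedding: we maintain the minimum spanning forest of an arbitrary fully dynamic graph in amortized time $O(\log^3 n)$. The best previous bound, even with randomization, was $O(\log^4 n/\log\log n)$.
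\end{abstract}

\section{Introduction}

This paper identifies a class of edge insertions, which we call \emph{tame}, that a deletions-only minimum spanning forest algorithm can be made to support at no extra cost. We use them to speed up fully dynamic algorithms, both for graphs on surfaces and for general graphs.

The edges of a weighted graph embedded on a surface fall into three disjoint sets: the minimum spanning tree $T$, the set $C$ of edges whose duals form the maximum spanning tree of the dual graph, and a set $X$ of leftover edges. The size of $X$ is the Euler genus $g$ of the surface, and the loops that the edges of $X$ form with $T$ generate its fundamental group. Eppstein~\cite{Epp03} introduced this \emph{tree-cotree decomposition} and showed how to maintain it in amortized time $O(\log n+\log^4 g)$ as the graph, its weights, and the surface change.

The second term in this bound is the cost of maintaining the minimum spanning forest of a general graph with $O(g)$ edges by the method of Holm, de Lichtenberg, and Thorup~\cite{HLT01}. For a graph of size $n$, that method keeps $O(\log n)$ deletions-only structures, each costing $O(\log^2 n)$ per edge. When an edge is deleted, every structure proposes a replacement, but only one proposal is used. The others cannot be added to an existing structure, so they start over as new edges, and each takes part in $O(\log n)$ rebuildings. This accounts for the four logarithms.

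We arrange the structures in a chain, and let each one hand its proposal directly to the next. If this is done \emph{before} the next structure performs the deletion, then the proposed edge is the heaviest edge on a cycle there. Such an insertion is tame, and we show that it costs only $O(\log^2 n)$.

\subsection{New Results}

All of the following bounds are deterministic and amortized, and the algorithms access edge weights only by comparing them.

\begin{itemize}
\item We maintain the tree-cotree decomposition given by the minimum spanning tree and maximum spanning cotree in time $O(\log n+\log^3 g)$ per update, under all the updates allowed in~\cite{Epp03} (Theorem~\ref{thm:maps}). This is optimal when $\log g=O(\log^{1/3}n)$.

\item We maintain the minimum spanning forest of any graph under edge insertions and deletions in time $O(\log n+\log^3 k)$ per update, where $k$ is the current number of edges outside the forest (Theorem~\ref{thm:graphs}). In particular the time is always $O(\log^3 n)$.

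\item When all insertions are tame, we obtain time $O(\log^2 n)$ per update (Theorem~\ref{thm:tame}). This covers any mixture of deletions and weight increases.
\end{itemize}

\subsection{Related Work}

The closest earlier results are Theorem~2 of~\cite{Epp03}, the $O(\log^4 n)$ algorithm of Holm et al.~\cite{HLT01} on which it rests, and the improvement of that algorithm by Holm, Rotenberg, and Wulff-Nilsen~\cite{HRW15}. The last of these takes amortized time $O(\log^4 n/\log\log n)$ in expectation, or $O(\log^4 n\log\log\log n/\log\log n)$ deterministically, on a word RAM. To our knowledge these were the fastest bounds known. A separate line of work concerns worst-case time per update~\cite{NSW17}, for which Meierhans, Probst Gutenberg, and Yeh~\cite{MPY26} recently obtained a randomized polylogarithmic bound.

For plane graphs, time $O(\log n)$ was achieved by Eppstein et al.~\cite{EITTWY92}. P\u{a}tra\c{s}cu and Demaine~\cite{PD06} proved an $\Omega(\log n)$ cell-probe lower bound for dynamic connectivity and minimum spanning forests. If there are no weights and any spanning forest will do, this lower bound is nearly met by the $O(\log n(\log\log n)^2)$ expected amortized time of Huang et al.~\cite{HHKPT23}. The unweighted results of~\cite{Epp03} use such a connectivity structure as a subroutine, and we do not improve them. Our subject is the weighted problem, where the gap has been much wider.

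Several of our ingredients are borrowed. Assigning levels to edges, and paying for a search of the smaller side of a cut by changing levels, is the method of~\cite{HLT01}. Rebuilding on the schedule of a binary counter goes back to Bentley and Saxe~\cite{BS80}, and was applied to spanning trees by Henzinger and King~\cite{HK97}. Passing changes from the forest of one subgraph to another subgraph is the idea behind sparsification~\cite{EGIN97}. Replacing tree paths by single edges is also standard~\cite{Epp94,HK97,HLT01,Epp03,NSW17}. What is new is a stronger invariant on the levels, which permits tame insertions, and a reduction that needs no other kind of insertion.

\section{Representing Maps and Forests}
\label{sec:rep}

Graphs may have loops and parallel edges, and we identify a subgraph with its edge set. We let $n$ be an upper bound on the number of edges present at any one time; for simple graphs, taking $n$ to be the number of vertices gives the same bounds. In time bounds, $\log x$ means $\log_2\max(x,2)$.

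We assume that weights are distinct, so that each graph $G$ has a unique minimum spanning forest $\msf(G)$. The other edges are \emph{nonforest edges}, and their number is the \emph{excess} of $G$. We use the following standard facts freely.
\begin{itemize}
\item An edge is a nonforest edge if and only if its endpoints are joined by a path of lighter edges. In that case the path joining them in $\msf(G)$ is such a path.
\item The lightest edge leaving any set of vertices belongs to $\msf(G)$.
\item If $H\subseteq G$ then $\msf(G)\cap H\subseteq\msf(H)$. If also $\msf(G)\subseteq H$, then $\msf(H)=\msf(G)$.
\item Deleting $e$ removes no forest edge other than $e$, and adds at most one. Inserting $e$ adds no forest edge other than $e$, and removes at most one.
\end{itemize}
To \emph{maintain} a forest means to report these changes after each update.

We use two deterministic representations of a changing forest, each taking logarithmic time per operation. \emph{Dynamic trees}~\cite{ST83} support linking, cutting, and finding or changing the root of a tree. On any given path they can find the heaviest edge, add a constant to integer labels on the edges, and find the last edge of minimum label. \emph{Euler tour trees}~\cite{HK99,HLT01} support linking, cutting, testing whether two vertices are connected, changing a value stored at a vertex, and finding the sum, minimum, or maximum of the values in a tree.

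A \emph{map} is a connected graph, with at least one edge, embedded on a closed surface so that every cell is a disk. As in~\cite{Epp03}, we represent it by its \emph{gem}~\cite{Lin82}, a cubic graph whose vertices are called \emph{flags} and whose edges form three perfect matchings $S_V$, $S_E$, and $S_C$. The vertices of the map correspond to the $S_E$-$S_C$ cycles, its cells to the $S_E$-$S_V$ cycles, and its edges to the $S_V$-$S_C$ cycles, which have length four. Exchanging $S_V$ and $S_C$ gives the dual map.

For a map with edge set $E$, let $T$ be the minimum spanning tree. Let $C$, the \emph{maximum spanning cotree}, consist of the edges whose duals form the maximum spanning tree of the dual map, and let $X=E\setminus(T\cup C)$. We need only one topological fact.

\begin{lemma}[Eppstein~\cite{Epp03}, Lemmas 1 and 2]
\label{lem:disjoint}
The sets $T$ and $C$ are disjoint. For any root of $T$, the loops that follow $T$ from the root to an edge of $X$, traverse that edge, and return along $T$ generate the fundamental group of the surface.
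\end{lemma}

By Euler's formula, $|X|$ equals the Euler genus $g$, which is within a factor of two of the usual genus.

\section{Levels and Tame Insertions}
\label{sec:tame}

Call the insertion of an edge \emph{redundant} if its endpoints are already joined by a path of lighter edges, and \emph{pendant} if it is not a loop and one of its endpoints was isolated. An insertion is \emph{tame} if it is redundant or pendant. A redundant insertion leaves the minimum spanning forest unchanged, and a pendant insertion adds the new edge to it.

In this section $G$ is a graph that never has more than $M$ edges, $F=\msf(G)$, and $L=\lceil\log_2 M\rceil$. Each edge has a \emph{level} in $\{0,\dots,L\}$. Let $G_i$ consist of all the vertices and the edges of level at most $i$, so that $G_L=G$ and $G_{-1}$ has no edges. An edge \emph{touches} a subgraph or vertex set if it has an endpoint there. We keep two invariants for each $i$ with $0\le i\le L$.
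\begin{description}
\item[(I1)] Each component of $G_i$ has at most $2^i$ edges.
\item[(I2)] An edge of level greater than $i$ that touches a component $K$ of $G_i$ is heavier than every edge of $K$.
\end{description}
Both hold automatically for $i=L$, and both survive the removal of any edge. Moving an edge between levels $i$ and $i+1$ changes only $G_i$, so it can affect the invariants only at index~$i$.

Invariant (I2) says that each component of $G_i$ is a single-linkage cluster: a component of the subgraph of all edges below some weight. The algorithm of~\cite{HLT01} does not have this property, because it moves all the forest edges on one side of a cut at once. We will instead move forest and nonforest edges together, in order of weight.

\begin{lemma}
\label{lem:closed}
Suppose that {\rm(I2)} holds, and let $K$ be a component of $G_i$.
\begin{enumerate}
\item[(a)] A path that starts in $K$, and whose edges are all lighter than some edge of $K$, lies in $K$.
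\item[(b)] $F\cap K$ is a spanning tree of $K$.
\item[(c)] If $K$ is not a component of $G_{i-1}$, then its heaviest edge has level $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the first edge of the path outside $K$ would touch $K$ and have level greater than $i$, contradicting (I2). For (b), apply (a) to the path in $F$ between the endpoints of each nonforest edge of $K$. In (c), every component of $G_{i-1}$ within $K$ is touched by a level-$i$ edge of $K$, and by (I2) this edge is heavier than all edges of that component.
\end{proof}

For each $i$ we store $F\cap G_i$ in Euler tour trees. Each vertex records its degree in $G_i$, and keeps its incident level-$i$ edges in a balanced search tree ordered by weight. These records are created when the vertex is first used. In time $O(\log M)$ we can then find the lightest and heaviest level-$i$ edges touching a tree of $F\cap G_i$, and also the \emph{volume} of the tree, the sum of the degrees in $G_i$ of its vertices. Changing the level of an edge by one takes time $O(\log M)$. Adding an edge to $G$ or to $F$, or removing one, affects all the levels and takes time $O(\log^2 M)$.

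\begin{lemma}
\label{lem:insert}
A tame insertion can be performed in time $O(\log^2 M)$, preserving the invariants and increasing the sum of the levels by at most $2L$.
\end{lemma}

\begin{proof}
Let the new edge be $f=xy$, where $y$ is isolated if the insertion is pendant. Let $\ell$ be the least index for which the component of $x$ in $G_\ell$ contains an edge heavier than $f$, or let $\ell=L$ if there is no such index. By Lemma~\ref{lem:closed}(b,c), we can find $\ell$ with one query per level. We add $f$ at level $\ell$, putting it in $F$ if the insertion is pendant.

We first check (I2). If $i<\ell$, then $G_i$ is unchanged and its component containing $x$ has no edge heavier than $f$. Neither does its component containing $y$. This is clear for a pendant insertion, and for a redundant one such a component would contain $x$ by Lemma~\ref{lem:closed}(a). If $\ell\le i<L$, then the component $K$ of $x$ in $G_i$ already had an edge heavier than $f$. Either $y$ was isolated, or it was in $K$ by Lemma~\ref{lem:closed}(a). So adding $f$ changes neither the heaviest edge of $K$ nor the set of higher-level edges touching $K$. Thus (I2) holds.

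The same argument shows that (I1) can fail at index $i$ only for the component of $x$, and only by one edge. We repair it for $i=\ell,\dots,L-1$ in that order. Suppose the component $K$ of $x$ in $G_i$ has $2^i+1$ edges, which we can tell from its volume. The lower indices have already been repaired, so $K$ is not a component of $G_{i-1}$, and its heaviest edge $h$ has level $i$. We raise $h$ to level $i+1$. This changes only $G_i$, where it replaces $K$ by one or two components with at most $2^i$ edges each. A higher-level edge touching one of them is either $h$ or a higher-level edge that touched $K$ before, so (I2) still holds.

The new edge adds at most $L$ to the sum of the levels, and there are at most $L$ raises.
\end{proof}

\begin{lemma}
\label{lem:delete}
A deletion can be performed, preserving the invariants and raising no levels, in time $O(\log^2 M+d\log M)$, where $d$ is the number of times that it lowers a level by one.
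\end{lemma}

\begin{proof}
Let the deleted edge be $e=yz$, with level $\ell$. We remove it, and if it was a nonforest edge we are done. Otherwise let $F$ denote the forest before the deletion, and perform the following round for $i=\ell,\dots,L$.
\begin{quote}
Let $Y_i$ and $Z_i$ be the vertex sets of the trees of $(F-e)\cap G_i$ that contain $y$ and $z$, and let $S$ be one of them with smaller volume. While some level-$i$ edge touches $S$, take the lightest such edge $f$. If $f$ has only one endpoint in $S$, add it to the forest and end the deletion. Otherwise lower it to level $i-1$.
\end{quote}
The time bound is immediate. Round $i$ changes only $G_{i-1}$, so when it begins, $G_i$ and $G_{i-1}$ are as they were before the deletion, apart from the loss of $e$. By Lemma~\ref{lem:closed}(b), $Y_i\cup Z_i$ is the vertex set of the former component of $G_i$ containing $e$.

We claim that no edge of $G_{i-1}$ leaves $S$ when round $i$ begins. Such an edge would join $Y_i$ to $Z_i$. The path in $F$ between its endpoints lay in $G_{i-1}$ by Lemma~\ref{lem:closed}(b), and so must pass through $e$. Therefore $\ell\le i-1$, and the edge joins $Y_{i-1}$ to $Z_{i-1}$. By induction it had level exactly $i-1$ when round $i-1$ began, so that round would have ended the deletion. This proves the claim. The claim remains true during round $i$, since we lower only edges with both endpoints in $S$.

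The volumes of $Y_i$ and $Z_i$ sum to at most $2(2^i-1)$, so at most $(2^i-1)/2$ edges of $G_i$ have both endpoints in $S$. Hence nothing is lowered when $i=0$. For $i>0$, lowering $f$ creates a component $K$ of $G_{i-1}$ that lies within $S$, so $K$ satisfies (I1). By (I2) before the change, $f$ is the heaviest edge of $K$. Any remaining level-$i$ edge touching $K$ is heavier than $f$, by the choice of $f$. Any edge of level greater than $i$ touching $K$ is heavier than $f$, by (I2) at index $i$. Thus (I2) is preserved as well.

Suppose that round $i$ finds an edge $f$ leaving $S$. No edge of lower level leaves $S$, and all other edges of level at least $i$ touching $S$ are heavier than $f$, for the two reasons just given. So $f$ is the lightest edge leaving $S$, and belongs to the new minimum spanning forest. It is not in $F-e$, because it has level $i$ and leaves a tree of $(F-e)\cap G_i$. The new forest is therefore $F-e+f$. If instead round $L$ finishes without finding such an edge, then no edge at all leaves $S$, and the new forest is $F-e$.
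\end{proof}

\begin{theorem}
\label{thm:tame}
Let a graph start with no edges, undergo tame insertions and arbitrary deletions, and never have more than $M$ edges. Then we can maintain its minimum spanning forest in amortized time $O(\log^2 M)$ per update.
\end{theorem}

\begin{proof}
The sum of the levels starts at zero and is never negative. By Lemmas~\ref{lem:insert} and~\ref{lem:delete}, the first $q$ updates therefore lower levels at most $2Lq$ times, and take total time $O(q\log^2 M)$.
\end{proof}

Any graph can be built by tame insertions, by growing each tree of its minimum spanning forest from a root and then adding the other edges. Increasing the weight of an edge amounts to a redundant insertion of a parallel copy, followed by a deletion.

\section{Dynamic Spanning Forests}

\subsection{Compressing a Forest}

We will apply Theorem~\ref{thm:tame} to graphs that differ in only a few edges from a large forest, and we cannot afford to insert the whole forest. The usual remedy is to replace paths by single edges. We need to check that this can be done on line using only tame insertions.

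\begin{lemma}
\label{lem:compress}
Let $B$ be a weighted forest with at most $n$ edges, stored in dynamic trees with all labels zero. Let $H$ be a graph that starts equal to $B$ and undergoes edge insertions and deletions. Then we can maintain a graph $\hat H$, initially empty, with the following properties.
\begin{enumerate}
\item[(a)] Each update to $H$ is translated in time $O(\log n)$ into $O(1)$ updates to $\hat H$. The change to $\msf(H)$ can be read in constant time from the changes to $\msf(\hat H)$.
\item[(b)] If the update to $H$ is a deletion or a redundant insertion, all the resulting insertions into $\hat H$ are tame.
\item[(c)] After $q$ updates, we can recover $B$, with all labels zero, in time $O(q\log n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We never link or cut the stored copy of $B$. Vertices outside $B$ are treated as one-vertex trees, and a reinserted edge is treated as a new edge.

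We keep a growing set of \emph{terminals}, initially empty. Each tree of $B$ that contains a terminal is rooted at its first terminal. Let $R$ be the union of the paths from the terminals to their roots. We ensure that every vertex of degree three or more in $R$ is a terminal. The terminals then divide $R$ into paths, called \emph{segments}, each running from a terminal up to its nearest terminal ancestor. Before inserting or deleting an edge of $H$, we make both of its endpoints terminals. Consequently each deleted edge of $B$ is a segment by itself, and every other segment lies entirely in $H$.

The graph $\hat H$ has the terminals as its vertices. It has one edge for each undeleted segment, \emph{named} by the heaviest edge of that segment, and one edge for each inserted edge still in $H$, named by that edge itself. Its edges are ordered by the weights of their names. Two edges will share a name only momentarily, and then the newer one counts as heavier.

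The graph $H$ consists of a subdivision of $\hat H$, together with trees of $B\setminus R$ that each meet the rest of $H$ in at most one vertex. So the cycles of $H$ correspond to those of $\hat H$, and the heaviest edge of a cycle of $H$ is the name of the heaviest edge of the corresponding cycle. It follows that the nonforest edges of $H$ are exactly the names of the nonforest edges of $\hat H$. Once the endpoints of an updated edge are terminals, we perform the same update on $\hat H$. The names of the edges entering and leaving $\msf(\hat H)$ then give the change to $\msf(H)$, and an insertion that is redundant in $H$ is redundant in $\hat H$.

It remains to describe how a nonterminal $x$ becomes a terminal. If the root of its tree is not a terminal, we make $x$ the root and add it to $\hat H$ as an isolated vertex. Otherwise let $p$ be the first vertex of $R$ on the path from $x$ to the root, and take the following two steps.
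\begin{itemize}
\item If $p$ is not a terminal, it is interior to a segment. Call the ends of this segment $u$ and $v$, so that its heaviest edge lies between $p$ and $v$. We make $p$ a terminal, insert $up$ into $\hat H$, insert $pv$, and then delete $uv$. The first insertion is pendant. The second is redundant, because $up$ and $uv$ are both lighter than $pv$.
\item If $x\ne p$, we make $x$ a terminal and insert an edge for the new segment from $x$ to $p$. This insertion is pendant.
\end{itemize}

To implement these steps, we label each edge of $R$ with a positive serial number identifying its segment, and leave the other labels zero. The edges labeled zero form an initial part of the path from $x$ to the root, so one minimum-label query finds $p$. If $p$ is not a terminal, the label of the edge above it identifies its segment. Naming and labeling the new segments takes $O(1)$ path operations. Finally, we can erase all labels with one path operation for each of the $O(q)$ segments.
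\end{proof}

\subsection{Arbitrary Insertions}

We now remove the restriction to tame insertions, at the cost of one logarithmic factor.

\begin{lemma}
\label{lem:chain}
Given $q$, we can maintain the minimum spanning forest of an initially empty graph $G$, through any on-line sequence of at most $q$ edge insertions and deletions, in total time $O(q\log^3 q)$.
\end{lemma}

\begin{proof}
We keep $F=\msf(G)$ in dynamic trees, together with a log of its changes. Let $J=\lfloor\log_2 q\rfloor$. We also keep subgraphs $H_0,\dots,H_J$ of $G$, called \emph{stages}, which are initially empty. Write $F_j=\msf(H_j)$ and $F_{J+1}=\emptyset$. The stages satisfy
\begin{equation}
\label{eq:chain}
H_0\cup\dots\cup H_J=G
\qquad\mbox{and}\qquad
F_{j+1}\subseteq H_j\quad(0\le j\le J).
\end{equation}
An edge of $F$ that lies in $H_j$ belongs to $F_j$, hence to $H_{j-1}$, and so on down to $H_0$. Thus (\ref{eq:chain}) implies $F_0=F$. We process update number $t$, for $t=1,2,\dots$, in two steps.

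\smallskip\noindent\emph{Step 1: find the new forest.}
If the update inserts an edge $e$, we update $F$ by comparing $e$ with the heaviest edge on the forest path between its endpoints, if there is such a path. We leave the stages alone until Step~2.

If the update deletes $e$, we visit the stages in the order $j=J,\dots,0$. If an edge $f$ has just entered $F_{j+1}$ and is not in $H_j$, we first insert $f$ into $H_j$. Then we delete $e$ from $H_j$, if it is present. Before this update $f$ was not in $F_{j+1}$, and it was a nonforest edge of stage $j+1$ just before $e$ was deleted there. So its endpoints are joined by lighter edges of the old $F_{j+1}$. All of these edges, possibly including $e$, are still in $H_j$ when $f$ is inserted. The insertion is therefore redundant and leaves $F_j$ unchanged, and the deletion then brings at most one edge into $F_j$. At the end (\ref{eq:chain}) holds again, and we copy the change in $F_0$ to $F$.

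\smallskip\noindent\emph{Step 2: rebuild.}
Let $2^r$ be the largest power of two dividing $t$. Let $U$ be $H_0\cup\dots\cup H_r$, together with $e$ if the update was an insertion. In either case $F\subseteq U\subseteq G$, so $\msf(U)=F$. We replace $H_r$ by $U$, and each of $H_0,\dots,H_{r-1}$ by $F$. Now $F_0=\dots=F_r=F$, and $H_r$ has only grown, so (\ref{eq:chain}) holds.

\smallskip
We claim that $|U\setminus F|\le 2^r$. The number $t-2^r$ is zero or a multiple of $2^{r+1}$, so after that many updates $H_0,\dots,H_r$ were all the same forest. Each later update added at most one edge to their union: the inserted edge in the case of an insertion, or the edge that entered $F_{r+1}$ in the case of a deletion. All other additions to these stages, in either step, were of edges already in the union. Hence $U$ has excess at most $2^r$, as claimed.

We implement stage $j$ by Lemma~\ref{lem:compress}, using a private copy $B_j$ of the forest $F$ as it was when the stage was last rebuilt. The compressed graph is handled by Theorem~\ref{thm:tame}. Search trees let us test membership in $H_j$ and keep a list of $H_j\setminus F_j$, in time $O(\log q)$ per operation.

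Stage $j$ is rebuilt once every $2^j$ updates. To rebuild it we discard its compressed graph, erase the labels of $B_j$, and bring $B_j$ up to date by replaying $O(2^j)$ logged changes to $F$. If $j=r$, we then insert the edges of $U\setminus F$, and these insertions are redundant. Until its next rebuilding, the stage thus receives at most $2^{j+1}$ insertions, all redundant, and at most $2^j$ deletions. By Lemma~\ref{lem:compress}(b), Theorem~\ref{thm:tame} applies with $M=O(2^j)$.

We must also list $U\setminus F$ before discarding the old stages. By (\ref{eq:chain}), an edge of $H_0\cup\dots\cup H_r$ lies either in $F_0$ or in one of the lists $H_j\setminus F_j$ with $j\le r$. No edge on these lists is in $F$. So $U\setminus F$ is the union of the lists, plus at most one edge of $F_0+e$ that was rejected by an insertion in Step~1. The lists have total length $O(2^r)$, and we form their union in time $O(2^r\log q)$.

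Altogether, stage $j$ costs $O(2^j\log^2 q)$ for each of its $O(q/2^j)$ periods between rebuildings. Summing over the $J+1$ stages gives the result.
\end{proof}

\subsection{Graphs of Low Excess}

A second use of compression makes the time depend on the current excess, rather than on the number of updates.

\begin{theorem}
\label{thm:graphs}
Let a weighted graph start with no edges and undergo arbitrary edge insertions and deletions. Then we can maintain its minimum spanning forest deterministically in amortized time $O(\log n+\log^3 k)$ per update, where $k$ is the excess at the time of the update. In particular, the amortized time is $O(\log^3 n)$.
\end{theorem}

\begin{proof}
We divide the updates into phases. A phase that begins with excess $k_0$ lasts for $\lfloor k_0/2\rfloor+1$ updates. At its start we have the current minimum spanning forest $B$ in dynamic trees, and a list of the $k_0$ nonforest edges. We apply Lemma~\ref{lem:compress} to $B$, first inserting these $k_0$ edges and then performing the updates of the phase. The compressed graph receives $O(k_0+1)$ updates, which we process by Lemma~\ref{lem:chain}. At the end of the phase we erase the labels, and apply the reported changes to $B$ and to the list. The whole phase takes time $O((k_0+1)(\log n+\log^3 k_0))$.

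An update changes the excess by at most one. So the excess before each update of the phase is at least $k_0/2$, and the next phase begins with excess at most $3k_0/2+1$. We may therefore charge the cost of each phase evenly to the updates of the preceding phase, within the stated bound. The first phase consists of one update and pays for itself.
\end{proof}

\section{Dynamic Tree-Cotree Decompositions}

\subsection{Update Operations}

We allow the same updates to a map as in~\cite[Section 4]{Epp03}: changing a weight, inserting an edge at a specified position in the gem, deleting an edge, and the duals of the last two, expansion and contraction. An insertion may split a cell, merge two cells by a handle, or add a crosscap, but we will not need to distinguish these cases. We use only two properties of the updates.
\begin{itemize}
\item Each structural update creates or destroys the $S_V$-$S_C$ cycle of one edge and changes $O(1)$ edges of type $S_E$. The rest of the gem is unchanged.
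\item An insertion or deletion adds or removes one edge of the underlying graph, without changing the endpoints of the others. An expansion or contraction does the same to the dual graph.
\end{itemize}

Updates can split and merge vertices of the graph or its dual, and Theorem~\ref{thm:graphs} does not directly allow this. We therefore spread each vertex out into a path. From each $S_E$-$S_C$ cycle of the gem choose all edges but one, and call the chosen edges \emph{struts}. For a set $P$ of edges of the map, let $\tilde P$ be the graph on the flags consisting of all the struts and, for each $e\in P$, one of the two $S_V$ edges of $e$. This edge is given the weight of $e$. The struts are ordered arbitrarily, below all other edges.

The struts form a forest, and contracting them turns $\tilde P$ into $P$. So $\msf(\tilde P)$ consists of the struts and $\msf(P)$, and $\tilde P$ has the same excess as $P$.

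\begin{lemma}
\label{lem:struts}
We can maintain a choice of struts in time $O(\log n)$ per update to the map, changing $O(1)$ struts each time.
\end{lemma}

\begin{proof}
Apply the $O(1)$ changes to the $S_E$ and $S_C$ edges one at a time, with removals first. The graph formed by these edges always has maximum degree two, so a spanning forest omits at most one edge of each component. We keep such a forest in Euler tour trees, with the endpoints of the omitted edges marked. A new edge joins the forest unless its endpoints are already connected. When a forest edge is removed, the omitted edge of its component, if any, replaces it. The struts are the edges of this forest.
\end{proof}

\subsection{Maintaining the Tree and Cotree}

As in~\cite{Epp03}, we look for $T$ within $T\cup X$ and for $C$ within $C\cup X$. Each of these sets is the complement of the tree found in the other, so we must order the work in such a way that one of the two trees can be found first.

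\begin{theorem}
\label{thm:maps}
Let a map with distinct edge weights undergo weight changes and edge insertions, deletions, expansions, and contractions. Then we can maintain its minimum spanning tree $T$, its maximum spanning cotree $C$, and the set $X$ of remaining edges, deterministically, in amortized time $O(\log n+\log^3 g)$ per update, where $g$ is the current Euler genus. An initial map of Euler genus $g$ requires preprocessing time $O(n\log n+g\log^3 g)$.
\end{theorem}

\begin{proof}
Let $P=E\setminus C$ and $D=E\setminus T$. We use two instances of Theorem~\ref{thm:graphs}. The \emph{primal structure} holds $\tilde P$. The \emph{dual structure} holds the graph built in the same way from $D$ in the dual map, with the order of the weights of $D$ reversed. By Lemma~\ref{lem:disjoint}, $T\subseteq P$ and $C\subseteq D$. Hence the forests of the two structures, apart from struts, are $T$ and $C$, and each graph has excess $|X|=g$. To initialize them we compute $T$ and $C$ by Kruskal's algorithm, and insert into each structure its forest followed by its $g$ other edges.

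First consider an update that decreases the weight of an edge $e$, inserts an edge $e$, or deletes the heaviest edge $e$ of the map. Let primes denote sets after the update. In all three cases, an edge outside $T\cup\{e\}$ still has a path of lighter edges between its endpoints, so $T'\subseteq T\cup\{e\}$. We proceed as follows.
\begin{enumerate}
\item Update the primal structure, including its struts and the weight of $e$, to represent the set $(P\cup\{e\})\cap E'$ in the new map. This set contains $T'$, so the structure finds $T'$.
\item Update the dual structure in the same way to represent $E'\setminus T'$. By Lemma~\ref{lem:disjoint} this set contains $C'$, so the structure finds $C'$.
\item Update the primal structure to represent $E'\setminus C'$.
\end{enumerate}
A weight change within a structure is a deletion followed by an insertion. By Lemma~\ref{lem:struts}, the first step takes $O(1)$ insertions and deletions, and so $T'$ differs from $T$ in $O(1)$ reported edges. The second step therefore also takes $O(1)$ insertions and deletions, so $C'$ differs from $C$ in $O(1)$ reported edges, and the same bound follows for the third step. These reports also give the changes to $X$. Both graphs have excess $g+O(1)$ throughout, so Theorem~\ref{thm:graphs} gives the stated time.

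Exchanging the roles of the two structures handles a weight increase, an expansion, or the contraction of the lightest edge. Finally, to delete an arbitrary edge we first increase its weight above all others, and to contract an arbitrary edge we first decrease its weight below all others.
\end{proof}

By Lemma~\ref{lem:disjoint}, $T$ and $X$ represent a system of generators for the fundamental group. If we keep $\msf(\tilde P)$ in dynamic trees, we can list any one of these loops in time $O(\log n)$ per edge. To list a tree path, find its heaviest edge, stop if that edge is a strut, and otherwise recurse on the two sides of it.

The $\log n$ term is necessary for comparison-based algorithms, by the usual reduction from sorting. Take two vertices joined by $n/2$ parallel edges on the sphere, and add any number $g\le n/2$ of loops through crosscaps. We can sort any $n/2$ numbers by making them the weights of the parallel edges, and then repeatedly raising the weight of the one tree edge above all others. This uses $O(n)$ updates and can be repeated indefinitely, so the amortized time per update is $\Omega(\log n)$. Theorem~\ref{thm:maps} is therefore optimal whenever $\log g=O(\log^{1/3}n)$.

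\section{Conclusions}

We have lowered the exponent of the logarithm from four to three, both for weighted tree-cotree decompositions and for fully dynamic minimum spanning forests. The bound one would most like is $O(\log n)$ for every genus, and we have neither proved nor refuted it. It would imply the same bound for general graphs: a graph can be kept connected by a spanning tree of very heavy edges, and any ordering of the edges around its vertices then makes it a map.

A nearer goal is $O(\log n+\log^2 g)$. Theorem~\ref{thm:tame} shows that deletions and tame insertions are no obstacle to it. The remaining difficulty is the insertion of a light edge between two large clusters, which can force many levels to rise at once. Can such insertions be handled without a logarithmic number of stages?

\raggedright
\end{document}
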